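\documentclass[12pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Av}{\mathbb{E}}

\title[Chains near the Falconer threshold]{Chains inside thin subsets of $\R^d$ near the Falconer threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bennett, Iosevich and Taylor found finite chains with prescribed gaps in every compact set $E\subset\R^d$ of Hausdorff dimension greater than $\frac{d+1}{2}$. We prove that dimension greater than $\frac d2+\frac{C}{\log d}$ also suffices, where $C$ is an absolute constant. Since no threshold below $\frac d2$ is possible, this is optimal up to an error that tends to zero as $d\to\infty$. Chains with one link give an improvement of the Mattila--Sj\"olin theorem in all sufficiently high dimensions. Above either threshold, a single interval of gaps serves for all chains, finite or infinite, and for all trees with a given bound on the degree. We also show that the pinned form of these results is false below $\frac{d+1}{2}$, for every $d\ge2$.
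\end{abstract}

\maketitle

\section{Introduction}

A basic question of geometric measure theory asks which point configurations are forced to appear in a set by its Hausdorff dimension alone. The simplest configuration is a pair of points, and it leads to the distance set $\Delta(E)=\{|x-y|:x,y\in E\}$. One may ask that $\Delta(E)$ have positive measure. One may also ask for more, namely that every distance in some interval occur. The second problem is the one that arises when the lengths in a configuration are prescribed in advance, and the standard result on it is the following.

\begin{theorem}[Mattila and Sj\"olin \cite{MS}]\label{ms}
If $E\subset\R^d$, $d\ge2$, is compact and $\dim_{\mathcal H}E>\frac{d+1}{2}$, then $\Delta(E)$ contains an interval.
\end{theorem}

Under the same hypothesis, arbitrarily many distances can be prescribed along a path.

\begin{theorem}[Bennett, Iosevich and Taylor \cite{BIT}]\label{bit}
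Let $E$ be as in Theorem \ref{ms}. For each $k\ge1$ there is a non-empty open interval $I_k$ such that, whenever $t_1,\dots,t_k\in I_k$, one can find distinct points $x^1,\dots,x^{k+1}\in E$ with $|x^{i+1}-x^i|=t_i$ for $1\le i\le k$.
\end{theorem}

Theorem \ref{bit} was extended to finite trees in \cite{IT,GIT}, with the same threshold. Pinned versions hold at higher thresholds \cite{PS,BFOP}, and infinite trees with constant gaps have been found in products of thick Cantor sets \cite{MT}. To our knowledge, the exponent $\frac{d+1}{2}$ has not been lowered in any dimension, even for $k=1$; see the discussion in \cite{BFOP}. In the other direction, Falconer \cite{F} constructed sets of every dimension less than $\frac d2$ whose distance sets are null. For the problem of positive measure, this example was recently shown to be sharp.

\begin{theorem}[OpenAI \cite{OAI}; see also \cite{BIY,ILLLR}]\label{oai}
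If $E\subset\R^d$, $d\ge2$, is compact and $\dim_{\mathcal H}E>\frac d2$, then $\Delta(E)$ has positive Lebesgue measure.
\end{theorem}

Burstein, Iosevich and Yavicoli \cite{BIY} showed in addition that $\Delta(E)$ carries a density in $L^p$, for some $p>1$, with power Fourier decay. These conclusions do not produce an interval of distances, and we shall not use them.

\subsection{Focus of this article}

We show that in high dimensions almost all of the gap between $\frac d2$ and $\frac{d+1}{2}$ can be removed from Theorems \ref{ms} and \ref{bit}.

\begin{definition}
Let $\mathcal T$ be a finite or countable tree, with a number $t_{vw}>0$, called a \emph{gap}, attached to each edge $vw$. We say that $E$ \emph{contains} $\mathcal T$ with these gaps if there are distinct points $x^v\in E$, one for each vertex, such that $|x^v-x^w|=t_{vw}$ for every edge. A \emph{chain} is a tree whose degrees are at most $2$.
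\end{definition}

\begin{theorem}\label{main}
There is an absolute constant $C_0$ with the following property. Let $d\ge2$, and let $E\subset\R^d$ be a compact set with
\[
\dim_{\mathcal H}E>s_d:=\min\left\{\frac{d+1}{2},\ \frac d2+\frac{C_0}{\log d}\right\}.
\]
Then for each $D\ge2$ there is a non-empty open interval $I$ such that $E$ contains every finite or countable tree with degrees at most $D$, with arbitrary gaps in $I$.

In particular, $\Delta(E)$ contains an interval, and one interval of gaps serves for chains of all lengths, including infinite ones.
\end{theorem}

The analytic content of Theorem \ref{main} is a bound for spherical averages with respect to a fractal measure.

\begin{theorem}\label{operator}
Let $\mu$ be a compactly supported probability measure on $\R^d$ such that $\mu(B(x,r))\le Cr^s$ for all $x$ and $r$, where $s>s_d$. There are bounded operators $T_t$ on $L^2(\mu)$, depending continuously on $t>0$ in the operator norm, such that
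\begin{equation}\label{density}
\iint\varphi(|x-y|)f(y)g(x)\,d\mu(y)\,d\mu(x)=\int_0^\infty\varphi(t)\langle T_tf,g\rangle\,dt
\end{equation}
for all real $f,g\in L^2(\mu)$ and $\varphi\in C_c(0,\infty)$. Moreover, there is $\theta>0$ such that, for $t$ in a compact set $J\subset(0,\infty)$ and all Borel sets $Z$,
\begin{equation}\label{improving}
\|T_t1_Z\|_{L^2(\mu)}\le C_J\,\mu(Z)^{\frac12+\theta}.
\end{equation}
\end{theorem}

By \eqref{density}, the operator with kernel $1_{\{||x-y|-t|\le\epsilon\}}$ equals $\int_{t-\epsilon}^{t+\epsilon}T_u\,du$. Composing $k$ such operators extends the upper bound of \cite{BIT} to the new range.

\begin{corollary}
For $\mu$ and $J$ as in Theorem \ref{operator}, $t_1,\dots,t_k\in J$ and $0<\epsilon<\frac12\min J$,
\[
\mu^{k+1}\left\{(x^1,\dots,x^{k+1}):\big||x^{i+1}-x^i|-t_i\big|\le\epsilon,\ 1\le i\le k\right\}\le(C'_J\epsilon)^k.
\]
\end{corollary}

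It is natural to hope that the first vertex of a chain can be chosen before the gaps. The threshold $\frac d2$ has been expected for this pinned problem as well; see \cite[Section 1]{BFOP}. That expectation is false.

\begin{theorem}\label{pinned}
For every $d\ge2$ and $s<\frac{d+1}{2}$ there is a compact set $E\subset\R^d$ with $\dim_{\mathcal H}E\ge s$ such that $\{|x-y|:x\in E\}$ has empty interior for every $y\in E$.
\end{theorem}

Consequently, when $s_d<\frac{d+1}{2}$, the interval in Theorem \ref{main} cannot be made independent of $D$. Otherwise we could take stars whose gaps exhaust a dense subset of $I$. A limit point of their centers would then have all of $I$ in its pinned distance set.

\begin{remark}
The statement one would most like to have is Theorem \ref{main} with $s_d=\frac d2$ for every $d\ge2$. We neither prove nor disprove it. Our constant $C_0$ is effective but large. For $d\le e^{2C_0}$ the threshold remains $\frac{d+1}{2}$, and what is new in Theorem \ref{main} is then the uniformity of the interval and the infinite configurations.
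\end{remark}

\subsection{Sources of the method}

The use of additive energy to prove an uncertainty principle is due to Dyatlov and Zahl \cite{DZ}. Lemma \ref{partition} adapts the ball-growing argument of Awerbuch and Peleg \cite{AP}, and Lemma \ref{structured} uses a large values argument of Hal\'asz--Montgomery type. Approximate rings of dilations go back to sum-product theory, as in Bourgain \cite{B}, and our argument with ratio sets follows Guth, Katz and Zahl \cite{GKZ}. The alternative between transversality and concentration near a subspace comes from Bourgain and Guth \cite{BG}. The passage from $L^2(\mu)$ bounds to chains refines the scheme of \cite{BIT,IT}. The grid in Section \ref{secpinned} is the parabolic one used by Iosevich and Senger \cite{IS}.

\section{Proof of Theorem \ref{operator}}

Here is the plan. We estimate the Fourier transform of the distribution of $|x-y|^2$ at frequencies $\lambda$ of size $R$. The large sieve gives the bound $R^{\frac d2-s}$ for each $\lambda$, and we must integrate over $\lambda$ at a cost of only a small power of $R$.

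Frequencies at which the large sieve can be improved by a factor $R$ are harmless. At the others, the relevant part of $\mu$ has additive structure, up to factors $R^{O(1)}$. The point is that these exponents do not depend on $d$, while the sets involved have about $R^{d/2}$ elements. When $d$ is large, the structure is therefore very strong.

We use this structure to replace both functions in the bilinear form by structured parts. The structured parts for $\lambda$ and $\lambda'$ are almost orthogonal unless $\lambda-\lambda'$ is a \emph{resonance} of an approximate group. Finally we show that resonances are rare. Many resonances would make the group approximately invariant under all dilations. It would then concentrate near a subspace, and on a subspace the positivity of $|x|^2$ rules out resonance.

We write $e(z)=e^{2\pi iz}$. In this section, constants implied by $\lesssim$ may depend on $d$, on $\mu$ and on a parameter $\eta$, but not on $R$. \emph{Constants implied by $O(\cdot)$ are absolute; in particular they do not depend on $d$.} We may take $R$ large in terms of $d$ and $\eta$, so a factor $\lesssim1$ can always be absorbed into a factor $R$.

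We rely on two groups of known results. The first can be found in \cite[Chapters 2 and 6]{TV}. The \emph{energy} of a finite set is its number of quadruples satisfying $a_1+a_2=a_3+a_4$.

\begin{theorem}\label{additive}
Let $A,A',Z$ be finite non-empty subsets of an abelian group, and let $K\ge2$.
\begin{itemize}
\item[(a)] \textup{(Ruzsa)} $|A-A'|\,|Z|\le|A-Z|\,|Z-A'|$.
\item[(b)] \textup{(Ruzsa)} $A\subset Z-Z+S$ for some set $S$ with $|S|\le|A+Z|/|Z|$.
\item[(c)] \textup{(Pl\"unnecke--Ruzsa)} If $|A-A|\le K|A|$, then $|mA-nA|\le K^{m+n}|A|$, where $mA$ is the $m$-fold sumset.
\item[(d)] \textup{(Balog--Szemer\'edi--Gowers)} If $A$ has energy at least $|A|^3/K$, then some $A_0\subset A$ satisfies $|A_0|\ge K^{-O(1)}|A|$ and $|A_0-A_0|\le K^{O(1)}|A|$.
\end{itemize}
\end{theorem}

The second is the multilinear Kakeya inequality of \cite{BCT,G,BG}, in the form given in \cite[Theorem 1]{CV}.

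\begin{theorem}\label{kakeya}
Let $2\le k\le n$. Let $\mathbf T_i$ be finitely many $r$-neighborhoods of lines in $\R^n$, with unit directions $v_i$, and let $a_i\ge0$ satisfy $\sum a_i=1$. Then
\[
\int_{\R^n}\Big(\sum_{i_1,\dots,i_k}|v_{i_1}\wedge\dots\wedge v_{i_k}|\prod_{j=1}^ka_{i_j}1_{\mathbf T_{i_j}}\Big)^{\frac1{k-1}}\le C_{k,n}r^n.
\]
\end{theorem}

We also need a standard form of the large sieve.

\begin{lemma}\label{sieve}
Let $\sigma\ge1$ and $1\le n\le d$. Let $\omega,\omega'$ be positive measures on $\{x\in\R^n:|x|\lesssim1\}$ that give mass at most $m$ and $m'$, respectively, to every ball of radius $1/\sigma$. For any complex measure $\nu$ on $\{|\xi|\lesssim\sigma\}$,
\begin{equation}\label{sieve1}
\int|\widehat\nu|^2\,d\omega\lesssim m\sigma^n\,(|\nu|\times|\nu|)\{|\xi-\xi'|\le1\}.
\end{equation}
For $\sigma\le|\tau|\le2\sigma$,
\begin{equation}\label{sieve2}
\Big|\iint f(a)g(b)e(\tau a\cdot b)\,d\omega(a)\,d\omega'(b)\Big|\lesssim(\sigma^nmm')^{\frac12}\|f\|_{L^2(\omega)}\|g\|_{L^2(\omega')}.
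\end{equation}
\end{lemma}

\begin{proof}
Choose an even Schwartz function $\psi$ with $\widehat\nu=\widehat\nu*\psi_\sigma$, where $\psi_\sigma=\sigma^n\psi(\sigma\,\cdot)$. Then $|\widehat\nu|^2\lesssim|\widehat\nu|^2*|\psi_\sigma|$, and $\omega*|\psi_\sigma|\lesssim m\sigma^n(1+|x|)^{-2n}$. Majorize $(1+|x|)^{-2n}$ by an integrable function whose Fourier transform is supported in the unit ball, and expand the square. This gives \eqref{sieve1}. For \eqref{sieve2}, let $\nu$ be the image of $g\omega'$ under $b\mapsto-\tau b$ and apply Cauchy--Schwarz.
\end{proof}

One more device will recur. If $p(a)$ and $q(b)$ are bounded vector-valued functions and $P$ is a polynomial with bounded degree and coefficients, then the Taylor series of the exponential gives
\begin{equation}\label{separate}
e\big(P(p(a),q(b))\big)=\sum_ic_i\,p_i(a)q_i(b),\qquad|p_i|,|q_i|\le1,\qquad\sum_i|c_i|\lesssim1.
\end{equation}
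The $p_i$ and $q_i$ are normalized monomials in $p$ and $q$. They do not depend on $P$, and the $c_i$ have a summable majorant that is uniform in $P$.

\subsection{Reduction to a discrete estimate}

Put $\Gamma=R^{-1}\Z^d$ and $N=R^{d/2}$. For finitely supported functions on $\Gamma$, with norms taken in counting measure, define
\[
B_\lambda(f,g)=\sum_{x,y}f(x)g(y)e(\lambda|x-y|^2).
\]

\begin{proposition}\label{discrete}
There is an absolute constant $C_1$ such that the following holds when $0<\eta<1$ and $d\ge e^{C_1/\eta}$. Let $F\subset\Gamma\cap B(0,1)$ satisfy
\begin{equation}\label{frost}
|F\cap B(x,r)|\le R^4Nr^{d/2}\qquad(x\in\R^d,\ r\ge1/R).
\end{equation}
Then, for all $f,g$ supported on $F$,
\[
\int_{R/2}^R|B_\lambda(f,g)|\,d\lambda\lesssim R^{3\eta}N\|f\|_2\|g\|_2.
\]
\end{proposition}

We first deduce Theorem \ref{operator}, with $C_0=3C_1$. After a translation and a dilation, $\mu$ is supported in $B(0,\frac12)$. We shall define $T_t=\sum_{j\ge0}T_t^j$, where $T^j_t$ has a kernel $K_t^j(x-y)$ that is jointly continuous in $t$ and $x-y$. For some $\alpha>0$ these will satisfy, uniformly for $t\in J$,
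\begin{equation}\label{pieces}
|K_t^j|\lesssim2^{dj},\qquad\|T_t^j\|_{L^2(\mu)\to L^2(\mu)}\lesssim2^{-\alpha j}.
\end{equation}
Continuity of $T_t$ then follows from uniform convergence. The bound \eqref{improving} follows by summing $\min\{2^{dj}\mu(Z),2^{-\alpha j}\mu(Z)^{1/2}\}$ over $j$. Below, the $j$th shell is $\{2^{j-1}\le|\cdot|<2^j\}$ for $j\ge1$, and the unit ball for $j=0$.

Suppose that $s>\frac{d+1}{2}$. This case is known \cite{BIT}. Let $\widehat{K_t^j}$ be the restriction to the $j$th shell of the Fourier transform of surface measure on the sphere of radius $t$. This is $\lesssim2^{-j(d-1)/2}$ in size. By \eqref{sieve2}, $\int_{|\xi|\le2^j}|\widehat{f\mu}|^2\lesssim2^{j(d-s)}\|f\|^2_{L^2(\mu)}$. Hence \eqref{pieces} holds with $\alpha=s-\frac{d+1}{2}$. Fourier inversion gives \eqref{density} for smooth $\varphi$, which is enough.

In the remaining case, $\frac d2+3\eta<s\le\frac{d+1}{2}$ with $\eta=C_1/\log d$. Let $K_t^j(z)$ be $2t$ times the integral of $e(\lambda(|z|^2-t^2))$ over $\lambda$ in the $j$th shell of $\R$. Now \eqref{density} is Fourier inversion in the variable $t^2$, and \eqref{pieces} will follow from
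\begin{equation}\label{continuous}
\int_{R/2}^R\Big|\iint f(x)g(y)e(\lambda|x-y|^2)\,d\mu(x)\,d\mu(y)\Big|\,d\lambda\lesssim R^{-\frac12}+R^{\frac d2+3\eta-s}
\end{equation}
for complex $f,g$ of norm one in $L^2(\mu)$.

Let $F$ consist of those $x_0\in\Gamma$ for which the cube $x_0+[0,1/R)^d$ has mass at least $R^{-3}N^{-1}$. Then \eqref{frost} holds. If $f$ or $g$ is restricted to the other cubes, the inner integral in \eqref{continuous} is $\lesssim N(R^{-3}N^{-2})^{1/2}=R^{-3/2}$ by \eqref{sieve2}. This accounts for the term $R^{-1/2}$.

On the cubes of $F$, write $x=x_0+a/R$ and $y=y_0+b/R$. Then
\[
\lambda|x-y|^2=\lambda|x_0-y_0|^2+\frac\lambda R\Big(2(x_0-y_0)\cdot(a-b)+\frac{|a-b|^2}{R}\Big).
\]
By \eqref{separate}, the inner integral becomes $\sum_ic_i(\lambda)B_\lambda(f_i,g_i)$. Here $f_i(x_0)$ is the integral of $p_if\,d\mu$ over the cube at $x_0$, so $\|f_i\|_2\lesssim R^{-s/2}$, and likewise for $g_i$. Proposition \ref{discrete} now gives \eqref{continuous}.

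\subsection{Proof of Proposition \ref{discrete}}

For $f$ on $\Gamma$ let $\widehat f(\xi)=\sum_xf(x)e(-x\cdot\xi)$. We regard this as a function on $\R^d/R\Z^d$ with its Haar probability measure. With $f_\lambda(x)=f(x)e(\lambda|x|^2)$, we have
\begin{equation}\label{form}
B_\lambda(f,g)=\sum_yg_\lambda(y)\widehat{f_\lambda}(2\lambda y).
\end{equation}
Note that $|F|\le R^4N$, so $\|g\|_1\le R^2N^{1/2}\|g\|_2$ for $g$ supported on $F$.

Suppose that $P\subset F$ has energy greater than $R^{-28}N^3$. Then $|P|\ge R^{-10}N$, and the energy is at least $R^{-40}|P|^3$. By Theorem \ref{additive}(d), there is an absolute constant $L_1\ge4$ such that any such $P$ contains an $L_1$-cluster, in the following sense.

\begin{definition}
For $L\ge L_1$, an \emph{$L$-cluster} is a set $A\subset F$ with $|A|\ge R^{-L_1}N$ and $|A-A|\le R^LN$. Put $X(A)=A+A-A$. Two $L$-clusters $A,A'$ are \emph{linked} if $|X(A)\cap X(A')|>R^{-16L}N$. An \emph{$L$-family} is a union of disjoint $L$-clusters, no two of which are linked.
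\end{definition}

The set $F$ contains at most $R^{2L}$ disjoint $L$-clusters. By Theorem \ref{additive}(c), each $L$-cluster satisfies
\begin{equation}\label{plun}
|mA-nA|\le R^{2L(m+n)}|A|\le R^{(2m+2n+1)L}N.
\end{equation}

The proposition rests on three lemmas.

\begin{lemma}\label{partition}
The set $F$ can be partitioned into $\lesssim R^\eta\log R$ parts. Each part either contains no $L_1$-cluster or is an $L$-family for some $L\le e^{O(1/\eta)}$.
\end{lemma}

\begin{lemma}\label{random}
Suppose that $P\subset F$ contains no $L_1$-cluster. If $f$ is supported on $P$ and $g$ on $F$, then $|B_\lambda(f,g)|\lesssim R^{-2}N\|f\|_2\|g\|_2$ for $R/2\le\lambda\le R$.
\end{lemma}

\begin{lemma}\label{structured}
Let $f$ be supported on an $L$-family, and suppose that $d\ge e^{C/\eta}L$ for a sufficiently large absolute constant $C$. There are functions $h^\lambda$, supported in $\Gamma\cap B(0,3)$, such that
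\[
\|h^\lambda\|_1\le R^{5L}N^{\frac12}\|f\|_2,\qquad\|\widehat{f_\lambda}-\widehat{h^\lambda}\|_\infty\le2R^{-6L}N^{\frac12}\|f\|_2,
\]
and $\int_{R/2}^R\|h^\lambda\|_2^2\,d\lambda\lesssim R^\eta\|f\|_2^2$.
\end{lemma}

Assume these for now. By Lemma \ref{partition} and Cauchy--Schwarz, it suffices to prove the bound $R^\eta N\|f\|_2\|g\|_2$ when $f$ and $g$ are each supported on a single part. By Lemma \ref{random} and symmetry, we may suppose that $f$ is supported on an $L$-family and $g$ on an $L'$-family, with $L\le L'$. If $C_1$ is large, Lemma \ref{structured} applies to both and gives functions $h^\lambda$ and $k^\lambda$.

In \eqref{form}, first replace $f_\lambda$ by $h^\lambda$. The error is at most $2R^{2-6L}N\|f\|_2\|g\|_2$. The resulting expression equals $\sum_xh^\lambda(x)\widehat{g_\lambda}(2\lambda x)$. Now replace $g_\lambda$ by $k^\lambda$, with an error of at most $2R^{5L-6L'}N\|f\|_2\|g\|_2$. Applying \eqref{sieve2} to what remains, we get
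\[
|B_\lambda(f,g)|\lesssim N\|h^\lambda\|_2\|k^\lambda\|_2+R^{-2}N\|f\|_2\|g\|_2.
\]
Integration in $\lambda$ and Cauchy--Schwarz finish the proof of Proposition \ref{discrete}. We turn to the lemmas.

\begin{proof}[Proof of Lemma \ref{partition}]
Put $L_{i+1}=73L_i$ and $k=\lceil2L_1/\eta\rceil$. Suppose that $P\subset F$ contains an $L_1$-cluster, and let $a_i$ be the largest size of an $L_i$-cluster in $P$. These numbers are non-decreasing and lie in $[R^{-L_1}N,R^4N]$. Hence $a_{i+1}\le R^\eta a_i$ for some $i\le k$.

Write $L=L_i$, and choose an $L$-cluster $A\subset P$ of size $a_i$. Let $A^+$ be the union of $A$ and a maximal collection of disjoint $L$-clusters in $P\setminus A$ that are linked to $A$. No $L$-cluster in $P\setminus A^+$ is linked to $A$.

If $A'$ is linked to $A$, apply Theorem \ref{additive}(a) with $Z=X(A)\cap X(A')$. By \eqref{plun}, $|A-A'|\le R^{34L}N$. A second application, with $Z=A$, gives $|A'-A''|\le R^{69L}N$ for any two of the clusters that make up $A^+$. There are at most $R^{2L}$ of them, so $A^+$ is an $L_{i+1}$-cluster. Therefore $|A^+|\le R^\eta|A|$.

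Replace $P$ by $P\setminus A^+$ and repeat, until no $L_1$-cluster remains. The sets $A$ selected with a given value of $i$ form an $L_i$-family. Thus $k$ families and one set without $L_1$-clusters cover at least a proportion $R^{-\eta}$ of the original $P$. Start with $P=F$, and apply the whole procedure again to the uncovered points. After $\lesssim R^\eta\log R$ rounds nothing is left.
\end{proof}

\begin{proof}[Proof of Lemma \ref{random}]
Normalize $\|f\|_2=\|g\|_2=1$. The part of $f$ where $|f|>R^4N^{-1/2}$ has $\ell^1$ norm at most $R^{-4}N^{1/2}$, so it contributes at most $R^{-2}N$. We may thus assume that $|f|\le R^4N^{-1/2}$. Since $P$ has energy at most $R^{-28}N^3$, we have $\|f_\lambda*f_\lambda\|_2^2\le R^{-12}N$. By \eqref{sieve2} and duality,
\[
\sum_{y\in F}|\widehat{f_\lambda}(2\lambda y)|^4\lesssim N^2\|f_\lambda*f_\lambda\|_2^2\le R^{-12}N^3.
\]
Now use H\"older's inequality in \eqref{form}, together with $\|g\|_{4/3}\le RN^{1/4}$.
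\end{proof}

The last lemma needs a count of resonances. For a finite set $H\subset\R^d$, let $\Av$ denote the average over $H$, and put
\[
\beta(\tau)=\max_{|v|,|w|\le1}\big|\Av_a\Av_b\,v(a)w(b)e(\tau a\cdot b)\big|.
\]
The maximum is over functions $v,w$ on $H$. The function $\beta$ is even and continuous.

\begin{proposition}\label{count}
Let $0<\eta<1$ and $L\ge1$, and let $d\ge e^{C/\eta}L$ for a sufficiently large absolute constant $C$. Let $H=-H$ be a finite non-empty subset of $B(0,2)$. Suppose that $H+H$ is covered by $R^L$ translates of $H$, and that
\begin{equation}\label{Hfrost}
|H\cap B(x,r)|\le R^Lr^{d/2}|H|\qquad(x\in\R^d,\ r\ge1/R).
\end{equation}
Then the set $\{|\tau|\le R:\beta(\tau)\ge R^{-L}\}$ has measure $\lesssim R^\eta$.
\end{proposition}

Its proof occupies the next subsection.

\begin{proof}[Proof of Lemma \ref{structured}]
First let $f\ne0$ be supported on a single $L$-cluster $A$. Put
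\[
H=A-A,\qquad\chi=|A|^{-1}1_A*1_H.
\]
Then $0\le\chi\le1$, $\chi=1$ on $A$, and $\chi$ is supported on $X(A)$. By Cauchy--Schwarz and Plancherel, $\|\widehat\chi\|_1\le(|H|/|A|)^{1/2}\le R^L$.

Let $\Omega_\lambda$ be the set where $|\widehat{f_\lambda}|>R^{-8L}N^{1/2}\|f\|_2$. It has measure at most $R^{16L}/N$. Define $u^\lambda$ by $\widehat{u^\lambda}=1_{\Omega_\lambda}\widehat{f_\lambda}$. Since $f_\lambda-\chi u^\lambda=\chi(f_\lambda-u^\lambda)$,
\begin{equation}\label{oneerror}
\|\widehat{f_\lambda}-\widehat{\chi u^\lambda}\|_\infty\le R^{-7L}N^{\frac12}\|f\|_2.
\end{equation}
We claim that
\begin{equation}\label{bessel}
\mathcal I:=\int_{R/2}^R\|u^\lambda\|_2^2\,d\lambda\lesssim R^\eta\|f\|_2^2.
\end{equation}

Let us check that Proposition \ref{count} applies to $H$, with $20L$ in place of $L$. By Theorem \ref{additive}(b) with $Z=A$, and \eqref{plun}, the set $H+H$ is covered by $R^{10L}$ translates of $H$. Next, count the pairs $(a,h)\in A\times(H\cap B(x,r))$ according to the value of $a+h$. By \eqref{frost},
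\[
|A|\,|H\cap B(x,r)|\le|A+H|\,R^4Nr^{d/2}.
\]
Hence $|H\cap B(x,r)|\le R^{8L}r^{d/2}|H|$.

Since $\|u^\lambda\|_2^2=\sum_xf_\lambda(x)\overline{u^\lambda(x)}$ and $1_A\le\chi$, Cauchy--Schwarz gives
\begin{equation}\label{tt}
\mathcal I^2\le\|f\|_2^2\iint\Big|\sum_x\chi(x)e\big((\lambda'-\lambda)|x|^2\big)u^\lambda(x)\overline{u^{\lambda'}(x)}\Big|\,d\lambda\,d\lambda'.
\end{equation}
The inner sum is always at most $\|u^\lambda\|_2\|u^{\lambda'}\|_2$. For a second bound, put $\tau=\lambda'-\lambda$. A translate of $A$ lies in $H$, so for every $\xi$,
\begin{align*}
\Big|\sum_x\chi(x)e(\tau|x|^2+\xi\cdot x)\Big|&=\frac1{|A|}\Big|\sum_{a\in A,\,b\in H}e\big(\tau|a+b|^2+\xi\cdot(a+b)\big)\Big|\\
&\le\frac{|H|^2}{|A|}\beta(2\tau)\le R^{3L}N\beta(2\tau).
\end{align*}
Also $\|\widehat{u^\lambda}\|_1\le R^{8L}N^{-1/2}\|u^\lambda\|_2$. By Fourier inversion, the inner sum in \eqref{tt} is at most $R^{19L}\beta(2\tau)\|u^\lambda\|_2\|u^{\lambda'}\|_2$.

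By Proposition \ref{count}, $R^{19L}\beta(2\tau)\le R^{-1}$ for all $|\tau|\le R/2$ outside a set of measure $\lesssim R^\eta$. Schur's test now gives $\mathcal I^2\lesssim\|f\|_2^2R^\eta\mathcal I$, which is \eqref{bessel}.

For an $L$-family $\bigcup_jA_j$, apply this construction to each non-zero $f_j=f1_{A_j}$, obtaining $\chi_j$ and $u_j^\lambda$. Let $X_j^*$ be the part of $X(A_j)$ that lies in no other $X(A_i)$, and set
\[
h^\lambda=\sum_j1_{X_j^*}\chi_ju_j^\lambda.
\]
The summands have disjoint supports, so $\|h^\lambda\|_2^2\le\sum_j\|u_j^\lambda\|_2^2\le\|f\|_2^2$. The integral bound follows from \eqref{bessel}. The $\ell^1$ bound holds because $h^\lambda$ is supported on at most $R^{9L}N$ points.

Finally, $|X(A_j)\setminus X_j^*|\le R^{-14L}N$, so the discarded part of $\chi_ju_j^\lambda$ has $\ell^1$ norm at most $R^{-7L}N^{1/2}\|f_j\|_2$. Add this to \eqref{oneerror} and sum over $j$, using $\sum_j\|f_j\|_2\le R^L\|f\|_2$.
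\end{proof}

\subsection{Counting resonances}

We now prove Proposition \ref{count}. Throughout, $M\ge L$. Call $\tau\in\R$ \emph{$M$-resonant} if $\beta(\tau)\ge R^{-M}$. Call $u\in\R$ an \emph{$(M,r)$-multiplier} if the dilate $uH$ is covered by $R^M$ translates of $H+B(0,r)$.

The following rules are immediate from the definition and the covering property of $H+H$.
\begin{itemize}
\item A multiplier remains one when $M$ or $r$ is increased.
\item Sums and differences of two $(M,r)$-multipliers are $(O(M),r)$-multipliers.
\item If $u$ is an $(M,r)$-multiplier with $|u|\le1$ and $u'$ is an $(M',r)$-multiplier, then $uu'$ is an $(M+M'+1,r)$-multiplier.
\end{itemize}
The next lemma translates between resonances and multipliers.

\begin{lemma}\label{dictionary}
Let $\sigma\in[1,R]$ be $M$-resonant.
\begin{itemize}
\item[(a)] $H$ is covered by $R^{O(M)}\sigma^{d/2}$ balls of radius $1/\sigma$.
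\item[(b)] If $|u|\le1$ and $u\sigma$ is $M$-resonant, then $u$ is an $(O(M),1/\sigma)$-multiplier.
\item[(c)] If $u$ is an $(M,1/\sigma)$-multiplier, then $u\sigma$ is $O(M)$-resonant.
\end{itemize}
\end{lemma}

\begin{proof}
There is a function $\phi(a)=\Av_b\,w(b)e(\sigma a\cdot b)$, with $|w|\le1$, such that $\Av|\phi|\ge R^{-M}$. Under the hypothesis of (b) there is a similar function $\phi'$ with $u\sigma$ in place of $\sigma$. We have
\[
\sum_{z\in H+H}\ \sum_{a\in H}|\phi(a)\phi'(a-z)|\ge R^{-2M}|H|^2.
\]
Hence $\Av_a|\phi(a)\phi'(a-z)|\ge R^{-O(M)}$ for some $z$.

Let $b,b'$ be independent and uniform in $H$. The function $a\mapsto\phi(a)\phi'(a-z)$ is the Fourier transform of a measure dominated by the distribution of $-\sigma(b+ub')$. By \eqref{sieve1} and \eqref{Hfrost}, two independent copies of $b+ub'$ lie within $1/\sigma$ of each other with probability at least $R^{-O(M)}\sigma^{-d/2}$. So there is a point $y$ with
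\begin{equation}\label{popular}
\mathbb P\big(|b+ub'-y|\le1/\sigma\big)\ge R^{-O(M)}\sigma^{-d/2}.
\end{equation}

To prove (a), take $u=1$ and fix a suitable $b'$ in \eqref{popular}. We find a subset $Z\subset H$, lying in a ball of radius $1/\sigma$, with $|Z|\ge R^{-O(M)}\sigma^{-d/2}|H|$. Now apply Theorem \ref{additive}(b).

To prove (b), note that for each fixed $b'$ the probability in \eqref{popular} is at most $R^L\sigma^{-d/2}$. Therefore the set
\[
Z=\{b'\in H:ub'\in y+H+B(0,1/\sigma)\}
\]
has at least $R^{-O(M)}|H|$ elements. By Theorem \ref{additive}(b), $H$ is covered by $R^{O(M)}$ translates of $Z-Z$. Since $u(Z-Z)\subset H+H+B(0,2/\sigma)$, part (b) follows.

To prove (c), let $G=\{b\in H:|\phi(b)|\ge\frac12R^{-M}\}$, so that $|G|\ge\frac12R^{-M}|H|$. By hypothesis, there is a translate of $H+B(0,1/\sigma)$ that contains $uh$ for at least $R^{-M}|H|$ points $h\in H$. Every point of $H$ lies in $|G|$ of the sets $G+z$ with $z\in H+H$. Averaging over $z$, we find a point $y$ and a set $H'\subset H$, with $|H'|\ge R^{-O(M)}|H|$, such that
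\[
uh=y+b(h)+\varepsilon(h)/\sigma,\qquad b(h)\in G,\qquad|\varepsilon(h)|\le1\qquad(h\in H').
\]
Consequently
\[
R^{-O(M)}\le\Av_h1_{H'}(h)\big|\Av_a\,w(a)e(-\sigma a\cdot y)\,e(u\sigma a\cdot h)\,e(-a\cdot\varepsilon(h))\big|.
\]
By \eqref{separate}, the right side is $\lesssim\beta(u\sigma)$.
\end{proof}

Parts (b) and (c) together give a \emph{division rule}. Let $\sigma\in[1,R]$ be $M$-resonant, and let $0\le p\le q$ be $(M,1/\sigma)$-multipliers with $1\le q\sigma\le R$. Then $q\sigma$ is $O(M)$-resonant, and $p/q$ is an $(O(M),1/(q\sigma))$-multiplier.

They also show that if $0\le\tau\le\tau'\le R$ are $M$-resonant and $\tau'\ge1$, then $\tau'-\tau$ is $O(M)$-resonant. Indeed, $1-\tau/\tau'$ is an $(O(M),1/\tau')$-multiplier.

Proposition \ref{count} is obtained by comparing the next two lemmas.

\begin{lemma}\label{grow}
Let $m=\lceil8/\eta\rceil+3$, $n=\lceil2(m+1)/\eta\rceil$ and $Q=R^{1/n}$. Suppose that the $L$-resonant points of $[0,R]$ have measure greater than $2R^\eta$. Then, for some $M\le e^{O(1/\eta)}L$, there is an $M$-resonant $\sigma\in[Q,Q^2]$ such that every $u\in[0,1]$ is an $(M,1/\sigma)$-multiplier.
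\end{lemma}

\begin{lemma}\label{rigid}
If $\sigma\in[1,R]$ is $M$-resonant and every $u\in[0,1]$ is an $(M,1/\sigma)$-multiplier, then $\sigma^d\le R^{O(M)}$.
\end{lemma}

Indeed, under the hypothesis of Lemma \ref{grow} these give $d\le O(nM)\le e^{O(1/\eta)}L$. This is excluded when $C$ is large, and Proposition \ref{count} follows.

\begin{proof}[Proof of Lemma \ref{grow}]
\emph{Step 1: many separated multipliers.} Let $\Lambda$ be the closed set of $L$-resonant points of $[0,R]$. We claim that for some $j$ with $m<j<n$, an interval of length $Q^j$ contains more than $Q^{\eta/2}$ points of $\Lambda$ that are $Q^{j-1}$-separated.

If not, start from a cover of $\Lambda$ by $2Q$ intervals of length $Q^{n-1}$ and refine it greedily, one scale at a time. This covers $\Lambda$ by $2Q^{1+n\eta/2}$ intervals of length $Q^m$. Their total length is at most $2R^\eta$, a contradiction.

Subtract the smallest of these separated points from all of them. The differences are $O(L)$-resonant, and the largest, $\sigma_0$, lies in $[Q^m,R/Q]$. Divide by $\sigma_0$. We obtain a $Q^{-1}$-separated set $V\subset[0,1]$ with $|V|>Q^{\eta/2}$. By Lemma \ref{dictionary}(b), its elements are $(O(L),1/\sigma_0)$-multipliers.

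\emph{Step 2: growth.} Starting with $U_0=\{0\}$, we construct sets $U_i\subset[0,i]$, numbers $\sigma_i\in[Q^{m-i},\sigma_0]$ and levels $M_i\le e^{O(i+1)}L$ with these properties:
\begin{itemize}
\item $U_i$ has $|V|^i$ elements and is $\frac12Q^{-3}$-separated;
\item $\sigma_i$ is $M_i$-resonant;
\item all elements of $U_i\cup V$ are $(M_i,1/\sigma_i)$-multipliers.
\end{itemize}
For $i=\lceil8/\eta\rceil$ the first property would give $Q^4\le2iQ^3+1$, which is false for large $R$. So the construction must stop earlier, and $\sigma_i\ge Q^3$ throughout.

Given $U_i$, consider the set of ratios
\[
\mathcal R=\big\{p/q\in[0,1]:\ q\in V-V,\ q>0,\ \text{and } p\in U_i-U_i\text{ or }p=q\big\}.
\]
It contains $0$ and $1$. Since $q\ge1/Q$, the division rule shows that its elements are $(O(M_i),Q^{-2})$-multipliers. If every point of $[0,1]$ is within $Q^{-2}$ of $\mathcal R$, we stop. In that case every $u\in[0,1]$ is an $(O(M_i),Q^{-2})$-multiplier.

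Otherwise, let $u_*\in[0,1]$ be at the largest distance $\delta>Q^{-2}$ from $\mathcal R$. One of $2u_*$ and $2u_*-1$ lies in $[0,1]$, and so is within $\delta$ of some $p/q\in\mathcal R$. Thus one of $p/(2q)$ and $(p+q)/(2q)$, call it $b$, is within $\delta/2$ of $u_*$. It follows that
\begin{equation}\label{gap}
b\in[0,1],\qquad\operatorname{dist}(b,\mathcal R)>\tfrac12Q^{-2}.
\end{equation}
Put $\sigma_{i+1}=q\sigma_i$ and $U_{i+1}=U_i+bV$. By the division rule, $\sigma_{i+1}$ is $O(M_i)$-resonant and $b$ is an $(O(M_i),1/\sigma_{i+1})$-multiplier. So the last two properties hold with $M_{i+1}=O(M_i)$.

To check the first, suppose that $|u+bv-u'-bv'|<\frac12Q^{-3}$, where $u,u'\in U_i$ and $v,v'\in V$. If $v=v'$, then $u=u'$. If $v>v'$, then $(u'-u)/(v-v')$ is within $\frac12Q^{-2}$ of $b$. Either this ratio belongs to $\mathcal R$, or it lies outside $[0,1]$, in which case $0$ or $1$ is still closer to $b$. Both alternatives contradict \eqref{gap}.

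\emph{Step 3: choice of $\sigma$.} Some $q\in V-V$ lies in $[Q^{-1},Q^{-\eta/4}]$. Let $j$ be the least integer with $\sigma:=q^j\sigma_0\le Q^2$. Then $\sigma\ge Q$ and $1\le j\le4n/\eta$. By the product rule, $q^j$ is an $(O(jL),1/\sigma_0)$-multiplier, so $\sigma$ is $O(jL)$-resonant. Since $1/\sigma\ge Q^{-2}$, Step 2 gives the remaining assertion.
\end{proof}

\begin{proof}[Proof of Lemma \ref{rigid}]
Put $r=1/\sigma$, $\rho=r^{1/10}$ and $\ell=\lfloor3d/5\rfloor$.

\emph{Step 1: $H$ avoids subspaces.} Let $\Pi$ be an affine subspace of dimension $\ell$, and let $H'$ be the part of $H$ within distance $\rho$ of $\Pi$. We claim that
\begin{equation}\label{flat}
|H'|\le R^{O(M)}r^{d/100}|H|.
\end{equation}
We may assume that $H'$ is non-empty. By Lemma \ref{dictionary}(c), $1/\rho$ is $O(M)$-resonant. Write
\[
1_H=|H'|^{-1}\sum_{z\in H+H}1_{H\cap(H'+z)},
\]
and insert this in both variables in the definition of $\beta(1/\rho)$.

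Consider the term with $a\in H'+z$ and $b\in H'+z'$. Let $\pi$ be the orthogonal projection onto the linear subspace parallel to $\Pi$. Then $a-\pi a=a_0+a'$ and $b-\pi b=b_0+b'$, where $a_0,b_0$ are fixed and $|a'|,|b'|\le\rho$. Hence $a\cdot b$ equals $\pi a\cdot\pi b+a'\cdot b'$, plus a function of $a$, plus a function of $b$. The factor $e(a'\cdot b'/\rho)$ is removed by \eqref{separate}.

By \eqref{Hfrost}, the projection of $|H|^{-1}$ times counting measure on $H\cap(H'+z)$ gives mass $\lesssim R^L\rho^{d/2}$ to each ball of radius $\rho$. So \eqref{sieve2}, applied in dimension $\ell$, bounds the term by $\lesssim R^L\rho^{(d-\ell)/2}\le R^L\rho^{d/5}$. Summing over $z$ and $z'$,
\[
R^{-O(M)}\le\beta(1/\rho)\lesssim\frac{|H+H|^2}{|H'|^2}R^L\rho^{d/5}.
\]
This proves \eqref{flat}.

\emph{Step 2: a small union of tubes.} Let $x,h$ be independent and uniform in $H$. For $z=(t,y)\in[0,1]\times\R^d$, put
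\[
\Theta(z)=\mathbb P\big(|y-x-th|\le r\big).
\]
Then $\int\Theta=c_dr^d$, where $c_d$ is the volume of the unit ball. For fixed $t$, the function $\Theta$ is supported in $H+tH+B(0,r)$. Since $t$ is a multiplier, Lemma \ref{dictionary}(a) shows that this set has volume at most $R^{O(M)}r^{d/2}$. Hence there is a set $Y\subset[0,1]\times\R^d$ with
\begin{equation}\label{Y}
\int_Y\Theta\gtrsim r^d,\qquad\Theta\ge R^{-O(M)}r^{d/2}\ \text{ on }Y.
\end{equation}

Fix $z\in Y$, and condition on the event $|y-x-th|\le r$. By \eqref{Hfrost}, each value of $h$ has conditional probability at most
\[
\frac{R^Lr^{d/2}}{|H|\Theta(z)}\le\frac{R^{O(M)}}{|H|}.
\]
By \eqref{flat}, the $\rho$-neighborhood of any $\ell$-dimensional affine subspace has conditional probability at most $R^{O(M)}r^{d/100}$. If this bound exceeds $\frac12$, the lemma is proved, so assume that it does not.

Put $k=\ell+2$, and take $k$ independent samples $h_1,\dots,h_k$ from the conditional distribution. With probability at least $2^{1-k}$, each sample after the first is at distance more than $\rho$ from the affine span of its predecessors. In that event
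\[
|(1,h_1)\wedge\dots\wedge(1,h_k)|\ge\rho^{k-1}.
\]
Apply Theorem \ref{kakeya} in $\R^{d+1}$ to the $r$-neighborhoods of the lines $\{(t,x+th):t\in\R\}$, with equal weights. It gives
\[
\int_Y\big(\Theta^k\rho^{k-1}\big)^{\frac1{k-1}}\lesssim r^{d+1}.
\]
By \eqref{Y}, and because $k-1\ge3d/5$,
\[
R^{-O(M)}r^{d/2}\lesssim(r/\rho)^{k-1}\le r^{27d/50}.
\]
Thus $\sigma^{d/25}\le R^{O(M)}$, as required.
\end{proof}

This completes the proof of Theorem \ref{operator}.

\section{Proof of Theorem \ref{main}}

By Frostman's lemma, $E$ supports a measure $\mu$ that satisfies the hypothesis of Theorem \ref{operator}. By \eqref{density} and continuity, the operators $T_t$ are symmetric and preserve positivity. We first find a subset of $E$ that reproduces itself for one gap. We then show that this property is stable when the gaps vary.

We shall use a pointwise version of $T_t$, whose construction is deferred to Section \ref{secnondeg}.

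\begin{lemma}\label{kernel}
For each $t>0$ there is a Borel family of finite measures $\kappa_t(x,\cdot)$ on $E$ such that, for each Borel set $Z$, we have $\kappa_t(x,Z)=T_t1_Z(x)$ for $\mu$-almost every $x$. For every $x$, the measure $\kappa_t(x,\cdot)$ has no atoms and is carried by $\{y:|x-y|=t\}$.
\end{lemma}

\subsection{Lower bound for constant gaps}

Since $\mu$ has no atoms, \eqref{density} gives $t_0>0$ and $c>0$ with $\langle T1,1\rangle=3c$, where $T=T_{t_0}$. Define Borel sets
\[
A_0=E,\qquad A_{n+1}=\{x\in A_n:T1_{A_n}(x)\ge c\}.
\]
By symmetry and positivity,
\[
\langle T1_{A_n},1_{A_n}\rangle-\langle T1_{A_{n+1}},1_{A_{n+1}}\rangle\le2\langle T1_{A_n},1_{A_n\setminus A_{n+1}}\rangle\le2c\,\mu(A_n\setminus A_{n+1}).
\]
Let $A=\bigcap_nA_n$. Summing over $n$ gives $\langle T1_A,1_A\rangle\ge c$, so $\mu(A)>0$. Since $T1_{A_n}\to T1_A$ in $L^2(\mu)$,
\begin{equation}\label{core}
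T_{t_0}1_A\ge c\quad\text{almost everywhere on }A.
\end{equation}

\subsection{Lower bound for variable gaps}

For a Borel set $Z\subset A$, let
\[
\Psi_t(Z)=\{x\in A:\kappa_t(x,A\setminus Z)<c/2\}.
\]
This set increases with $Z$. By \eqref{core}, we have $|(T_t-T_{t_0})1_A|+T_t1_Z\ge c/2$ almost everywhere on it. For $t\in J=[t_0/2,2t_0]$, Chebyshev's inequality and \eqref{improving} give
\[
\mu(\Psi_t(Z))\le\frac8{c^2}\Big(\|T_t-T_{t_0}\|^2+C_J^2\,\mu(Z)^{1+2\theta}\Big).
\]
Choose first a small $\zeta\in(0,\mu(A))$, and then a small open interval $I\subset J$ around $t_0$, so that
\begin{equation}\label{stable}
\mu(Z)\le\zeta\ \text{ and }\ t\in I\quad\Longrightarrow\quad\mu(\Psi_t(Z))\le\zeta/D.
\end{equation}
These choices do not involve the tree.

Now let $\mathcal T$ have degrees at most $D$ and gaps in $I$, and choose a root. For each vertex $v$ define
\[
Z_v^0=\emptyset,\qquad Z_v^{n+1}=\bigcup_{w\text{ a child of }v}\Psi_{t_{vw}}(Z_w^n).
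\]
By induction and \eqref{stable}, the sets $Z_v^n$ increase with $n$ and have measure at most $\zeta$. Hence $E_v=A\setminus\bigcup_nZ_v^n$ has positive measure.

If $x\in E_v$ and $w$ is a child of $v$, then $\kappa_{t_{vw}}(x,A\setminus Z_w^n)\ge c/2$ for all $n$. Letting $n\to\infty$, we obtain
\begin{equation}\label{step}
\kappa_{t_{vw}}(x,E_w)\ge c/2\qquad\text{for every }x\in E_v.
\end{equation}

\section{Non-degeneracy}\label{secnondeg}

It remains to choose the vertices so that no two coincide. By \eqref{step} and Lemma \ref{kernel}, each $x\in E_v$ is at distance $t_{vw}$ from infinitely many points of $E_w$. List the vertices of $\mathcal T$ in order of their distance from the root. Choose the first point anywhere in the set attached to the root. When a vertex $w$ with parent $v$ is reached, choose $x^w\in E_w$ at distance $t_{vw}$ from $x^v$, avoiding the finitely many points already used. This proves Theorem \ref{main}, once we establish Lemma \ref{kernel}.

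\begin{proof}[Proof of Lemma \ref{kernel}]
Fix a countable dense rational subspace of $C(E)$ that contains $1$. For almost every $x$, the map $f\mapsto T_tf(x)$ is a positive linear functional on this subspace, so it is given by a finite measure $\kappa_t(x,\cdot)$. The identity $\int f\,d\kappa_t(x,\cdot)=T_tf(x)$ almost everywhere extends to bounded Borel $f$, by the monotone class theorem and the boundedness of $T_t$.

Let $B,B'$ be closed balls with rational centers and radii such that $|x-y|\ne t$ on $B\times B'$. By \eqref{density} and continuity, $\langle T_t1_{B'},1_B\rangle=0$. Thus $\kappa_t(x,B')=0$ for almost every $x\in B$. The countably many products $B\times B'$ cover $\{|x-y|\ne t\}$, so $\kappa_t(x,\cdot)$ is carried by the required sphere for almost every $x$.

Let $a(x)$ be the largest mass of an atom of $\kappa_t(x,\cdot)$. Summing over the dyadic cubes $W$ of side $2^{-j}$ and using \eqref{improving}, we get
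\[
\int a^2\,d\mu\le\sum_W\|T_t1_W\|_{L^2(\mu)}^2\le C\max_W\mu(W)^{2\theta}.
\]
The right side tends to zero as $j\to\infty$, so $a=0$ almost everywhere. Finally, set $\kappa_t(x,\cdot)=0$ on a Borel null set containing all exceptional $x$.
\end{proof}

\section{Proof of Theorem \ref{pinned}}\label{secpinned}

The idea is that a radius depending on the pin turns incidences with spheres into incidences with hyperplanes, and these can be avoided on a parabolic grid.

Assume $s>0$, and write $x=(x',x_d)$. For $a\in\mathbb Q$ and $x_d>0$, put
\[
\xi=\Phi_a(x)=\Big(-\frac{x'}{x_d},\ \frac{|x|^2-a}{2x_d}\Big).
\]
Then
\begin{equation}\label{linearize}
|x-y|^2-|y|^2-a=-2x_d\,(y_d-\xi'\cdot y'-\xi_d).
\end{equation}
With $x'/x_d$ held fixed, the derivative of $\xi_d$ with respect to $x_d$ is $(|x|^2+a)/(2x_d^2)$. So $\Phi_a$ is a local diffeomorphism away from the set $\{|x|^2+a=0\}$.

Enumerate the pairs $(B_j,a_j)$ in which $B_j$ is a closed ball with rational center and radius, $a_j\in\mathbb Q$, and $|y|^2+a_j>(\operatorname{diam}B_j)^2$ for all $y\in B_j$. We construct probability measures $\mu_j$ with smooth densities and decreasing compact supports $K_j\subset\{x_d>0\}$ such that
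\begin{itemize}
\item[(i)] $\sup_{x,r}r^{-s}\mu_j(B(x,r))<C_2$;
\item[(ii)] $|x-y|^2\ne|y|^2+a_j$ whenever $x\in K_j$, $y\in K_j\cap B_j$ and $j\ge1$.
\end{itemize}
Choose $\mu_0$ arbitrarily, and then choose $C_2$ so that (i) holds for it.

Given $\mu_{j-1}$, multiply it by a smooth cutoff that vanishes near the null sets $\partial B_j$ and $\{|x|^2+a_j=0\}$, and normalize. If the cutoff removes little enough mass, the resulting measure $\mu'$ still satisfies (i).

Let $\psi\ge0$ be smooth, with integral $1$ and support in $B(0,\epsilon)$. For an integer $q\ge1$ and $\vartheta\in\{0,\frac12\}$, put
\[
G_{q,\vartheta}=(q^{-1}\Z)^{d-1}\times q^{-2}(\Z+\vartheta),\qquad w_{q,\vartheta}(z)=q^{d-1}\sum_{p\in G_{q,\vartheta}}\psi\big(q^2(z-p)\big).
\]
Define $\nu_q$ to be $w_{q,0}\,\mu'$ inside $B_j$ and $(w_{q,1/2}\circ\Phi_{a_j})\,\mu'$ outside $B_j$.

Let $x,y$ lie in the support of $\nu_q$, with $y\in B_j$. If $x\in B_j$, then the inequality in (ii) holds by the choice of $(B_j,a_j)$. If $x\notin B_j$, then $y_d-\xi'\cdot y'-\xi_d$ is within $C\epsilon q^{-2}$ of $q^{-2}(\Z+\frac12)$, where $C$ depends only on $\mu'$ and $a_j$. Fix $\epsilon$ with $C\epsilon<\frac12$. Then \eqref{linearize} gives (ii), for every $q$.

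The integral of $w_{q,\vartheta}$ over a ball of radius $r\le1$ is at most a constant times
\[
q^{d-1}r^d\ \ (r\le q^{-2}),\qquad q^{1-d}r\ \ (q^{-2}\le r\le q^{-1}),\qquad r^d\ \ (r\ge q^{-1}).
\]
Each of these is at most $r^{(d+1)/2}$ in its range. Since $\Phi_{a_j}$ is a local diffeomorphism near the support of $\mu'$, we have $\nu_q(B(x,r))\le C'r^{(d+1)/2}$ for small $r$, with $C'$ independent of $q$. As $s<\frac{d+1}{2}$, there is $r_0>0$, independent of $q$, such that $\nu_q(B(x,r))\le\frac12C_2r^s$ for $r\le r_0$.

The periodic functions $w_{q,\vartheta}$ have mean one and periods tending to zero, so $\nu_q\to\mu'$ weakly as $q\to\infty$. Because $\mu'$ has a bounded density with compact support, the convergence is uniform on balls of radius at least $r_0$. For large $q$, the normalization of $\nu_q$ therefore satisfies (i), and we take it as $\mu_j$.

Let $E=\bigcap_jK_j$. Any weak limit of the $\mu_j$ is supported on $E$ and gives mass at most $C_2r^s$ to open balls of radius $r$. Hence $\dim_{\mathcal H}E\ge s$. If $y\in E$ and $a>-|y|^2$ is rational, then $y\in B_j$ and $a=a_j$ for some $j$. By (ii), no point of $E$ is at distance $\sqrt{|y|^2+a}$ from $y$. These numbers are dense in $(0,\infty)$, which proves Theorem \ref{pinned}. \qed

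\begin{thebibliography}{99}

\bibitem{AP} B. Awerbuch and D. Peleg, \emph{Sparse partitions}, Proc. 31st IEEE Symposium on Foundations of Computer Science (1990), 503--513.

\bibitem{BCT} J. Bennett, A. Carbery and T. Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. \textbf{196} (2006), 261--302.

\bibitem{BIT} M. Bennett, A. Iosevich and K. Taylor, \emph{Finite chains inside thin subsets of $\R^d$}, Anal. PDE \textbf{9} (2016), 597--614; arXiv:1409.2581.

\bibitem{BFOP} T. Borges, B. Foster, Y. Ou and E. Palsson, \emph{Nonempty interior of pinned distance and tree sets}, arXiv:2503.15709.

\bibitem{B} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. \textbf{112} (2010), 193--236.

\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011), 1239--1295.

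\bibitem{BIY} W. Burstein, A. Iosevich and A. Yavicoli, \emph{Falconer's conjecture through descent and chaining}, arXiv:2611.14867.

\bibitem{CV} A. Carbery and S. I. Valdimarsson, \emph{The endpoint multilinear Kakeya theorem via the Borsuk--Ulam theorem}, J. Funct. Anal. \textbf{264} (2013), 1643--1663; arXiv:1205.6371.

\bibitem{DZ} S. Dyatlov and J. Zahl, \emph{Spectral gaps, additive energy, and a fractal uncertainty principle}, Geom. Funct. Anal. \textbf{26} (2016), 1011--1094.

\bibitem{F} K. J. Falconer, \emph{On the Hausdorff dimensions of distance sets}, Mathematika \textbf{32} (1985), 206--212.

\bibitem{GIT} A. Greenleaf, A. Iosevich and K. Taylor, \emph{Realizing trees of configurations in thin sets}, arXiv:2401.11597.

\bibitem{G} L. Guth, \emph{The endpoint case of the Bennett--Carbery--Tao multilinear Kakeya conjecture}, Acta Math. \textbf{205} (2010), 263--286.

\bibitem{GKZ} L. Guth, N. H. Katz and J. Zahl, \emph{On the discretized sum-product problem}, Int. Math. Res. Not. (2021), 9769--9785.

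\bibitem{ILLLR} K. Inami, J. Li, Y. Liang, B. Liu and F. Romero Acosta, \emph{On the proof of Falconer distance conjecture}, arXiv:2611.13789.

\bibitem{IS} A. Iosevich and S. Senger, \emph{Sharpness of Falconer's $\frac{d+1}{2}$ estimate}, Ann. Acad. Sci. Fenn. Math. \textbf{41} (2016), 713--720.

\bibitem{IT} A. Iosevich and K. Taylor, \emph{Finite trees inside thin subsets of $\R^d$}, arXiv:1903.02662.

\bibitem{MS} P. Mattila and P. Sj\"olin, \emph{Regularity of distance measures and sets}, Math. Nachr. \textbf{204} (1999), 157--162.

\bibitem{MT} A. McDonald and K. Taylor, \emph{Infinite constant gap length trees in products of thick Cantor sets}, arXiv:2211.10750.

\bibitem{OAI} OpenAI, \emph{The Falconer distance conjecture in all dimensions}, preprint (2026), github.com/openai/math.

\bibitem{PS} Y. Peres and W. Schlag, \emph{Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions}, Duke Math. J. \textbf{102} (2000), 193--251.

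\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
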